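\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\setenumerate{itemsep=4pt}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\Qb}{\overline{\mathbf{Q}}_3}
\newcommand{\musc}{\mu_{\mathrm{sc}}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Explicit Ramsey graphs beyond the spectral bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
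  For every fixed $s$, we give explicit $K_s$-free graphs on $n$ vertices
  with independence number $n^{O(\log s/s)}$. This proves constructively
  that $r(K_s,K_t)\geq t^{\Omega(s/\log s)}$. The previous constructive
  exponent was about $\log s/\log\log s$, and the true exponent is $s-1$.
  The result answers a question of Ihringer and Mattheus, and settles one
  of Alon and Pudl\'ak up to the factor $\log s$. Other choices of
  parameters give graphs with equally small independent sets whose spectrum
  is semicircular, or which are $K_{a,b}$-free with the largest possible
  order of edge density.
\end{abstract}

\maketitle

\section{Introduction}

A basic feature of random graphs is that they have no large independent
set. It is also one of the hardest features to reproduce explicitly. The
usual tool is \emph{spectral pseudorandomness}: if a $d$-regular graph
$\Gamma$ has $n$ vertices and its non-trivial eigenvalues are at most
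$\lambda$ in absolute value, then its independence number satisfies
\begin{equation}\label{eq-ratio}
  \alpha(\Gamma)\leq n\lambda/d.
\end{equation}
For $d\leq n/2$ one always has $\lambda\gg\sqrt d$, so this bound is never
better than a constant times $n/\sqrt d$. The independence number of a
random graph of the same degree is close to $n/d$.

Forey, Fres\'an, Kowalski and Wigderson~\cite{ffkw,jacobian} recently
constructed dense $K_{2,3}$-free graphs whose eigenvalues follow Wigner's
semicircle law $\musc$. They asked whether such graphs beat
\eqref{eq-ratio} by a power of $n$ (see \cite[\S2.3]{ffkw} and
\cite[Question~1.3]{jacobian}). Behind their question lies a general
problem: given a graph $H$, find explicit $H$-free graphs with nearly the
smallest possible independence number. Equivalently, prove constructive
lower bounds for the Ramsey number $r(H,K_t)$, the least $n$ such that
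every $H$-free graph on $n$ vertices has an independent set of size $t$.

The classical case is $H=K_s$ with $s$ fixed. Here
$r(K_s,K_t)=t^{s-1+o(1)}$, by the theorems of Erd\H{o}s--Szekeres~\cite{es}
and Brada\v{c}~\cite{bradac}. In 2001, Alon and Pudl\'ak~\cite{ap} asked
for an explicit construction with exponent $\Omega(s)$. The best exponent
known for large $s$ is about $\log_2s/\log_2\log_2s$. It is due to
Ihringer and Mattheus~\cite{im}, who ask whether one can at least reach
$s^{\varepsilon}$ for some $\varepsilon>0$.

We reach the exponent $\Omega(s/\log s)$, with graphs defined by one
equation over a finite field. Fix integers $a\geq2$ and $g\geq2a$, and an
even integer $m>a$. Consider polynomials $P_0,\dots,P_{2g}$ in $a$
variables, where $P_j$ has total degree at most $2m+j$. Together they have
\[
  M=\sum_{j=0}^{2g}\binom{2m+j+a}{a}
\]
coefficients, which we list in any fixed order as $c=(c_0,\dots,c_{M-1})$.
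Put
\begin{equation}\label{eq-F}
  F(x,y)=P_0(x)+P_0(y)+\sum_{j=1}^{g}
  \bigl(P_j(x)P_{g+j}(y)+P_j(y)P_{g+j}(x)\bigr).
\end{equation}
For a finite field $k$ of characteristic $2$ and $c\in k^M$, let
$\Gamma(k,c)$ be the graph with vertex set $k^a$ in which distinct
vertices $x$ and $y$ are adjacent if and only if $F(x,y)=0$.

\begin{theorem}\label{th-main}
  Let $k=\Ff_2(\gamma)$ be a field with $q=2^h$ elements, and let
  $\Gamma(k)=\Gamma(k,c)$, where
  \begin{equation}\label{eq-c}
    c_i=\gamma^{B^i},\qquad B=\lfloor h^{1/M}\rfloor.
  \end{equation}
  Write $n=q^a$ for the number of vertices and put $d=n/q$. If $h$ is
  large enough in terms of $(a,g,m)$, then the following hold.
  \begin{enumerate}
  \item The graph $\Gamma(k)$ does not contain $K_{2a+2}$.
  \item Its independence number satisfies
    \[
      \alpha(\Gamma(k))\leq(2g+2)^h+1=n^{\log_2(2g+2)/a}+1.
    \]
  \item If $2g+2\geq a(a+1)$, then $\Gamma(k)$ does not contain $K_{a,b}$
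    for $b=(2m+2g)^a+1$.
  \item The average degree is $(1+O(q^{-1/2}))d$, and every eigenvalue of
    the adjacency matrix $A$ other than the largest is
    $O(n^{1/m}\sqrt d)$.
  \item Let $W=A-q^{-1}(J-I)$, where $J$ is the all-ones matrix. For
    $1\leq\ell\leq m$,
    \[
      \frac1n\Tr\Bigl(\bigl(W/\sqrt d\bigr)^{\ell}\Bigr)
      =\int x^{\ell}\,d\musc(x)+O(q^{-1/2}).
    \]
    If $m$ tends to infinity sufficiently slowly with $h$, then the
    eigenvalues of $A/\sqrt d$ converge in distribution to $\musc$.
  \end{enumerate}
\end{theorem}

Throughout, implied constants may depend on $(a,g,m)$. Taking $g=2a$, and
$h$ maximal subject to $(4a+2)^h+1<t$, gives our main application.

\begin{corollary}\label{cor-ramsey}
  Fix $s\geq6$ and let $a=\lfloor s/2\rfloor-1$. As $t\to\infty$, the
  graphs $\Gamma(k)$ show that
  \[
    r(K_s,K_t)\gg t^{a/\log_2(4a+2)}.
  \]
  The exponent is $(\frac12-o(1))s/\log_2s$ as $s\to\infty$.
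\end{corollary}

\begin{remark}
  Some comments on these statements are in order.
  \begin{enumerate}
  \item For $s=32$ the exponent exceeds $2.5$, and for $s=1000$ it exceeds
    $45$. The exponents obtained in~\cite{im} are about $2.1$ for $s=33$
    and $2.9$ for $s=1000$.
  \item The graphs are \emph{strongly explicit}: adjacency is decided in
    time polynomial in $\log n$. One finds an irreducible polynomial of
    degree $h$ over $\Ff_2$ by Shoup's algorithm~\cite{shoup} and then
    evaluates~\eqref{eq-F}. The proof also shows that, once $h$ is large
    enough, the same polynomial $F$ works over every finite extension
    of~$k$.
  \item Take $a\geq4$ and $2g+2=a(a+1)$. Then $\Gamma(k)$ is
    $K_{a,b}$-free with $(\frac12+o(1))n^{2-1/a}$ edges, which is optimal
    up to a constant by the K\H{o}v\'ari--S\'os--Tur\'an
    theorem~\cite{kst}. At this density, \eqref{eq-ratio} cannot give less
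    than a constant times $n^{(a+1)/(2a)}$. Part~(2) is smaller by a power
    of $n$ for all $a\geq15$, and it has the form $n^{O(\log a/a)}$. For
    comparison, every $K_{a,b}$-free graph has $\alpha\gg n^{1/a}$.
  \item The result has limits. It does not answer the question
    of~\cite{ffkw,jacobian} for $K_{2,3}$ or $C_4$ themselves, and it
    misses the exponent requested by Alon and Pudl\'ak by a factor
    $\log s$. We do not estimate how large $h$ must be, or how slowly $m$
    must grow in~(5). In particular, unlike~\cite{im}, we claim no
    uniformity in~$s$.
  \end{enumerate}
\end{remark}

Section~\ref{sec-discussion} explains why the spectrum alone is not enough
and describes earlier work. In Section~\ref{sec-proof} we prove parts
(1)--(3) of the theorem, and with them Corollary~\ref{cor-ramsey}; this
argument is short and elementary. Section~\ref{sec-spectrum} proves the
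spectral statements, using Deligne's form of the Riemann hypothesis over
finite fields. Section~\ref{sec-variants} treats other forbidden graphs and
identifies the source of the logarithmic loss.

\section{Discussion and historical background}\label{sec-discussion}

\subsection{Why is the spectrum not enough?}

It is suggested in \cite[\S2.3]{ffkw} that a continuous limiting spectrum
should make \eqref{eq-ratio} far from sharp. The graphs of that paper show
that some further input is needed. They have vertex set $k\times k$. Two
vertices are joined in $\Gamma_K(k)$ if their sum lies on the hyperbola
$xy=1$, and in $\Gamma_B(k)$ if it lies on the cubic $y=x^3$.

\begin{proposition}
  If $|k|=Q^2$ with $Q$ odd, then $\Gamma_K(k)$ and $\Gamma_B(k)$ have an
  independent set of size $Q^2(Q-1)/2=(\frac12+o(1))n^{3/4}$.
\end{proposition}

\begin{proof}
  The non-zero cosets of $\Ff_Q$ in $k$ fall into $(Q-1)/2$ opposite
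  pairs. Let $Y$ be the union of one coset from each pair. The sum $(x,y)$
  of two elements of $\Ff_Q\times Y$ has $x\in\Ff_Q$ and $y\notin\Ff_Q$,
  so it lies on neither curve.
\end{proof}

Thus \eqref{eq-ratio} can be sharp up to a constant for graphs with
semicircular spectrum, just as it is for the polarity graphs studied by
Mubayi and Williford~\cite{mw}. Our bound on the independence number comes
instead from the rank of $I+A$ modulo $2$. Theorem~\ref{th-main} shows
that this rank can be very small while the real spectrum looks random.

\subsection{History}

Earlier constructive work falls into three groups.
\begin{enumerate}
\item For small $s$, Alon~\cite{alon} obtained the exponent $3/2$ for
  $s=3$. Kostochka, Pudl\'ak and R\"odl~\cite{kpr} obtained $8/5$, $5/3$
  and $2$ for $s=4,5,6$, and Kandasamy, Zhou and Segal~\cite{kzs} obtained
  $7/4$ for $s=5$. Note that \eqref{eq-ratio} can never give an exponent
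  larger than~$2$.
\item For large fixed $s$, Alon and Pudl\'ak~\cite{ap} obtained the
  exponent $\Omega(\sqrt{\log s/\log\log s})$. This stood until the work
  of Ihringer and Mattheus~\cite{im}.
\item In the diagonal case, the construction of Frankl and
  Wilson~\cite{fw} has been superseded by two-source extractors, and
  Li~\cite{li} gives graphs with no clique or independent set of size
  $(\log n)^C$. These results do not bound the clique number by a
  constant.
\end{enumerate}

\subsection{The ideas of the proof}

The closest work is~\cite{im}, and we follow its plan. One starts from an
incidence geometry in characteristic $2$, in which a rank computation
bounds all independent sets. One then passes to an algebraic subset of the
vertices to destroy the large cliques. The rank bound that we use is of the
type proved by Blokhuis and Moorhouse~\cite{bm}.

In~\cite{im}, cliques are bounded by B\'ezout's theorem, and the resulting
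bound is exponential in the dimension. We choose the subset generically
instead. A clique of size $s$ then has $sa$ degrees of freedom and must
satisfy $\binom s2$ conditions, so none exists when $s>2a+1$, whatever the
degrees of the equations.

The shape $s/\log s$ of the exponent also has a precedent. In their work on
nearly orthogonal sets over finite fields, Chawin and Haviv~\cite{ch} and
Haviv, Mattheus, Milojevi\'c and Wigderson~\cite{hmmw} showed by the
probabilistic method that $K_s$-free graphs with a rank bound of this
strength exist. The use of generic or random polynomials to avoid small
subgraphs is due to Blagojevi\'c, Bukh and Karasev~\cite{bbk} and to
Bukh~\cite{bukh}. Giving the $P_j$ distinct degrees is a device from the
work of Dvir and Lovett~\cite{dl}, and \eqref{eq-c} is Kronecker's
substitution.

\section{Proof of Theorem~\ref{th-main}: independent sets and
  subgraphs}\label{sec-proof}

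Write vectors of length $2g+2$ as $u=(u_*,u_0,u_1,\dots,u_{2g})$, and put
\[
  \omega(u,v)=u_*v_0+u_0v_*+\sum_{j=1}^g(u_jv_{g+j}+u_{g+j}v_j).
\]
In characteristic $2$, this is a non-degenerate alternating form. With
\[
  \Phi(x)=(1,P_0(x),\dots,P_{2g}(x)),
\]
we have $F(x,y)=\omega(\Phi(x),\Phi(y))$. Part~(2) holds for every choice
of coefficients, as a special case of the following lemma.

\begin{lemma}\label{lm-rank}
  Let $|k|=q=2^h$. Let $G$ be a $t\times t$ matrix over $k$ of rank at
  most $D$, whose diagonal entries are zero and whose other entries are
  non-zero. Then $t\leq D^h+1$.
\end{lemma}

\begin{proof}
  Let $G_i$ be obtained by raising each entry of $G$ to the power $2^i$.
  This operation is a field automorphism, so $G_i$ has rank at most $D$.
  Since $q-1=1+2+\dots+2^{h-1}$, the entrywise product of
  $G_0,\dots,G_{h-1}$ is $J-I$. An entrywise product is a submatrix of the
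  tensor product, so $J-I$ has rank at most $D^h$. Its rank is also at
  least $t-1$.
\end{proof}

We apply this to the matrix $(F(x,y))$, with $x$ and $y$ ranging over an
independent set and $D=2g+2$. This proves~(2).

For the other parts, let $C=(C_0,\dots,C_{M-1})$ be indeterminates. We say
that a property of pairs $(k,c)$ holds \emph{generically} if there is a
non-zero $\Delta\in\Ff_2[C]$ such that it holds for every finite field $k$
of characteristic $2$ and every $c\in k^M$ with $\Delta(c)\neq0$.

\begin{lemma}\label{lm-kronecker}
  A property that holds generically holds for the coefficients
  \eqref{eq-c} when $h$ is large enough.
\end{lemma}

\begin{proof}
  For large $h$ we have $B>\deg\Delta$. By uniqueness of expansions in
  base $B$, the polynomial $\Delta(T,T^B,\dots,T^{B^{M-1}})\in\Ff_2[T]$ is
  non-zero and has degree less than $B^M\leq h$. It does not vanish at
  $\gamma$, which has degree $h$ over $\Ff_2$.
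\end{proof}

Let $K$ be an algebraic closure of $\Ff_2(C)$.

\begin{lemma}\label{lm-null}
  If a finite system of polynomial equations and inequations with
  coefficients in $\Ff_2[C]$ has no solution in $K$, then generically its
  specialization at $C=c$ has no solution in~$k$.
\end{lemma}

\begin{proof}
  Replace each inequation $f\neq0$ by an equation $fz=1$ with a new
  unknown $z$. By the Nullstellensatz, the equations generate the unit
  ideal over $\Ff_2(C)$. After clearing denominators, we find a non-zero
  $\Delta\in\Ff_2[C]$ in the ideal that they generate over $\Ff_2[C]$. A
  solution at $C=c$ would force $\Delta(c)=0$.
\end{proof}

The lemma extends to finite unions of systems, by multiplying the
polynomials $\Delta$. We may therefore require certain points to be
distinct. When we work over $K$, the polynomials $P_j$ are always taken
with coefficients $C$.

We record a standard interpolation fact. Let $x_1,\dots,x_s$ be distinct
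points of $L^a$, for any field $L$, with $s\leq2m+1$. Then the linear map
\begin{equation}\label{eq-eval}
  L^M\longrightarrow L^{s(2g+1)},\qquad
  c\longmapsto(P_j(x_i))_{i,j},
\end{equation}
is surjective. Indeed, for each $i$, a suitable product of $s-1$ affine
functions vanishes at all the points except $x_i$.

\begin{lemma}\label{lm-trdeg}
  Let $x_1,\dots,x_s\in K^a$ be distinct, with $s\leq2m+1$. The
  transcendence degree $\tau$ over $\Ff_2$ of the field generated by the
  coordinates of $\Phi(x_1),\dots,\Phi(x_s)$ satisfies
  \[
    \tau\geq s(2g+1)-sa.
  \]
\end{lemma}

\begin{proof}
  The matrix of \eqref{eq-eval} has entries in $\Ff_2(x_1,\dots,x_s)$, and
  it has an invertible square submatrix of size $s(2g+1)$. We can
  therefore solve for $s(2g+1)$ of the $C_i$ in terms of the remaining
  ones, the $sa$ coordinates of the points, and the values $P_j(x_i)$.
  Since the $C_i$ are algebraically independent, we get
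  $M\leq(M-s(2g+1))+sa+\tau$.
\end{proof}

To bound $\tau$ from above, we adjoin the vectors $\Phi(x_i)$ one at a
time. If a vector lies in an affine subspace of dimension $\delta$ defined
over the field generated so far, then adjoining it raises the
transcendence degree by at most $\delta$.

\begin{proof}[Proof of Theorem~\ref{th-main}\,(1)]
  Let $s=2a+2$, so that $s\leq2m$ and $s\leq g+2$. By
  Lemmas~\ref{lm-kronecker} and~\ref{lm-null}, it suffices to show that
  there are no distinct $x_1,\dots,x_s\in K^a$ for which the vectors
  $v_i=\Phi(x_i)$ are pairwise orthogonal. Suppose that there are, and
  number them so that $v_1,\dots,v_\rho$ is a basis of their span. The
  span is totally isotropic, so $\rho\leq g+1$.

  We claim that adjoining $v_i$ raises the transcendence degree by at most
  $2g+2-i$. If $i\leq\rho$, then $v_i$ is a solution of the $i$ equations
  \[
    \omega(v_1,v)=\dots=\omega(v_{i-1},v)=0,\qquad v_*=1.
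  \]
  The first $i-1$ linear forms are independent because $\omega$ is
  non-degenerate. The form $v\mapsto v_*$ is not in their span, because it
  does not vanish at $v_i$. So the solution space has dimension $2g+2-i$.

  If $i>\rho$, then $v_i$ is a linear combination of $v_1,\dots,v_\rho$.
  Comparing first coordinates shows that it lies in their affine span,
  which has dimension $\rho-1\leq g\leq2g+2-i$. This proves the claim.

  Summing over $i$ gives $\tau\leq s(2g+1)-\binom s2$. By
  Lemma~\ref{lm-trdeg}, we get $\binom s2\leq sa$, that is, $s\leq2a+1$.
  This is a contradiction.
\end{proof}

Corollary~\ref{cor-ramsey} is now proved.

\begin{proof}[Proof of Theorem~\ref{th-main}\,(3)]
  We use two generic properties. The first is that the images under $\Phi$
  of any $a$ distinct points are linearly independent. If this failed over
  $K$, one of the images would lie in the affine span of the others, and
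  so
  \[
    \tau\leq(a-1)(2g+1)+a-2.
  \]
  Lemma~\ref{lm-trdeg} would then give $2g+3\leq a^2+a$, contrary to our
  assumption. Linear dependence is expressed by the vanishing of minors,
  so Lemma~\ref{lm-null} applies.

  For the second property, let $P_j^+$ be the homogeneous part of $P_j$ of
  degree $2m+j$. Generically, no $a$ of these forms have a common non-zero
  root over $\bar k$. Indeed, the resultant of $a$ forms in $a$ variables
  is a polynomial in their coefficients which is non-zero modulo $2$, as
  it equals $1$ when the forms are powers of the $a$ variables. In
  particular no $P_j^+$ is zero, so the polynomials $1,P_0,\dots,P_{2g}$
  have distinct degrees.

  Assume both properties, and let $x_1,\dots,x_a$ be distinct vertices.
  The polynomials $F(x_i,Y)$ span an $a$-dimensional subspace $V$ of the
  span of $1,P_0,\dots,P_{2g}$. Every common neighbour of the $x_i$ is a
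  common zero of $V$. If $1\in V$, there are none. Otherwise, Gaussian
  elimination gives a basis of $V$ whose leading forms are $a$ distinct
  forms $P_j^+$. The corresponding projective hypersurfaces have no common
  point at infinity, so their intersection is finite. By B\'ezout's
  theorem, it has at most $(2m+2g)^a$ points.
\end{proof}

\section{Moments, weights and the semicircle law}\label{sec-spectrum}

We first compute the moments of the spectrum for random coefficients, and
then transfer the estimate to generic coefficients. Let $W$ be the centred
adjacency matrix of $\Gamma(k,c)$, as in Theorem~\ref{th-main}\,(5). Let
$\kappa_\ell$ be the $\ell$-th moment of $\musc$, which is $0$ for odd
$\ell$ and a Catalan number for even $\ell$. Put
\[
  T_\ell(k,c)=\Tr(W^\ell)-\kappa_\ell\,nd^{\ell/2}.
\]

We use the following inequality of Mingo and Speicher~\cite{ms}. If $G$ is
a connected multigraph with no bridge, and $Z$ is a real symmetric
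$N\times N$ matrix with operator norm $\|Z\|$, then
\begin{equation}\label{eq-ms}
  \Bigl|\sum_{u\colon V(G)\to\{1,\dots,N\}}\ \prod_{ij\in E(G)}
  Z(u_i,u_j)\Bigr|\leq N\|Z\|^{|E(G)|}.
\end{equation}

\begin{proposition}\label{pr-random}
  Let $c$ be uniformly distributed in $k^M$. For $1\leq\ell\leq m$, we
  have $\Ee|T_\ell(k,c)|^2\ll n^2d^{\ell}/q$.
\end{proposition}

\begin{proof}
  Let $\Omega=\{u\in k^{2g+2}\mid u_*=1\}$ and $N=|\Omega|=q^{2g+1}$. By
  the surjectivity of \eqref{eq-eval}, the values of $\Phi$ at any $2m$ or
  fewer distinct points are independent and uniform in $\Omega$. The
  diagonal of $W$ is zero, and $W(x,y)=Z(\Phi(x),\Phi(y))$ for $x\neq y$,
  where
  \[
    Z(u,v)=\mathbf 1_{\omega(u,v)=0}-\frac1q
    =\frac1q\sum_{t\in k^\times}\psi(t\omega(u,v)).
  \]
  Here $\psi\colon k\to\{\pm1\}$ is a non-trivial additive character.

  We need three facts about $Z$. Write $u=(1,u_0,u')$, so that
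  $\omega(u,v)=u_0+v_0+\omega'(u',v')$ with $\omega'$ non-degenerate on
  $k^{2g}$. Then $Z=\sum_{t\neq0}\Pi_t\otimes H_t$, where the matrices
  $\Pi_t=(q^{-1}\psi(tu_0+tv_0))$ are mutually orthogonal projections and
  the symmetric matrices $H_t=(\psi(t\omega'(u',v')))$ satisfy
  $H_t^2=q^{2g}I$. Hence
  \begin{equation}\label{eq-norm}
    \|Z\|=q^g=(N/q)^{1/2}.
  \end{equation}
  Next, for fixed $u$ and uniform $v$, the event $\omega(u,v)=0$ has
  probability exactly $1/q$, since it determines $v_0$. Hence
  \begin{equation}\label{eq-one}
    \Ee_v|Z(u,v)|\leq\frac2q,\qquad
    \Ee_vZ(u,v)^2=\frac1q\Bigl(1-\frac1q\Bigr).
  \end{equation}
  Finally, if $u\neq w$, then $\omega(u,v)-\omega(w,v)$ is a non-zero
  affine function of $v'$. So $v$ is orthogonal to both $u$ and $w$ with
  probability at most $q^{-2}$. It follows that, for all $u$ and $w$,
  \begin{equation}\label{eq-two}
    \Ee_v|Z(u,v)Z(w,v)|\leq\frac4{q^2}+\frac2q\mathbf 1_{u=w}.
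  \end{equation}

  Let $G$ be a connected loopless multigraph with $\nu$ vertices, $e$
  edges and all degrees even. Put
  $\theta(G)=\Ee\prod_{ij\in E(G)}Z(u_i,u_j)$, with the $u_i$ independent
  and uniform in $\Omega$. If $G$ is a tree with every edge doubled, then
  \eqref{eq-one} gives
  \begin{equation}\label{eq-tree}
    n^\nu\theta(G)=nd^{e/2}(1-1/q)^{e/2}.
  \end{equation}
  We claim that in all other cases
  \begin{equation}\label{eq-nontree}
    n^\nu|\theta(G)|\ll_e nd^{e/2}q^{-1/2}.
  \end{equation}

  Suppose first that $\nu>e/2+1$. As all degrees are even, $G$ has no
  bridge. By \eqref{eq-ms} and \eqref{eq-norm},
  \[
    n^\nu|\theta(G)|\leq n^\nu N^{1-\nu}(N/q)^{e/2}
    =nd^{e/2}(n/N)^{\nu-1-e/2}.
  \]
  This suffices because $n/N\leq1/q$.

  Suppose next that $\nu<e/2+1$. Using $|Z|\leq1$, we discard the edges
  outside a spanning tree and apply \eqref{eq-one} leaf by leaf. This
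  gives $n^\nu|\theta(G)|\ll nd^{\nu-1}$, which suffices because
  $d\geq q$.

  Suppose finally that $\nu=e/2+1$. If the underlying simple graph were a
  tree, every edge would have even multiplicity, hence multiplicity $2$,
  and we have excluded this case. So there is a connected spanning simple
  subgraph with exactly one cycle, of length $j\geq3$. We discard the other
  edges and average over the vertices off the cycle, each of which
  contributes at most $2/q$. We then apply \eqref{eq-two} to one vertex of
  the cycle, and find that the cycle contributes at most
  \[
    \frac4{q^2}\Bigl(\frac2q\Bigr)^{j-2}
    +\frac2q\cdot\frac1N\Bigl(\frac2q\Bigr)^{j-3}\ll q^{-j}.
  \]
  Thus $n^\nu|\theta(G)|\ll d^\nu=nd^{e/2}/q$, and \eqref{eq-nontree} is
  proved.

  Now expand $\Tr(W^\ell)$ as a sum over closed walks, and group the walks
  by their pattern of repeated vertices. A pattern with multigraph $G$
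  contributes $n(n-1)\cdots(n-\nu+1)\theta(G)$ to the expectation. As in
  Wigner's theorem, exactly $\kappa_\ell$ patterns give doubled trees.
  Hence $|\Ee T_\ell|\ll nd^{\ell/2}q^{-1/2}$.

  It remains to bound the variance. Two walks with no common vertex give
  independent terms, since $2\ell\leq2m$. Two walks with a common vertex,
  with multigraphs $G_1$ and $G_2$, together form a connected multigraph
  $G$ with even degrees, $2\ell$ edges and $\nu\leq\nu_1+\nu_2-1$
  vertices. By \eqref{eq-tree} and \eqref{eq-nontree}, each such pattern
  contributes at most
  \[
    n^\nu|\theta(G)|+n^{\nu_1+\nu_2-1}|\theta(G_1)\theta(G_2)|
    \ll nd^\ell
  \]
  to the variance. Since $n\geq q$, the proposition follows.
\end{proof}

The next statement converts a mean-square bound for point counts into a
generic bound. This principle is familiar from the stratification of
exponential sums (see Fouvry--Katz~\cite{fk} and especially Xu~\cite{xu}).
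We include a proof of the version that we need.

\begin{proposition}\label{pr-weights}
  Let $f_j\colon X_j\to\Aa^M$ be finitely many separated morphisms of
  finite type over $\Ff_2$, and let $b_j$ and $e_j$ be integers. For a
  field $k$ with $q=2^h$ elements and $c\in k^M$, put
  \[
    T(k,c)=\sum_jb_jq^{e_j}\,|f_j^{-1}(c)(k)|.
  \]
  If $\Ee|T(k,c)|^2\ll q^w$ for all $h$, then $|T(k,c)|\ll q^{w/2}$ holds
  generically, with a constant independent of $k$ and $c$.
\end{proposition}

\begin{proof}
  Fix an isomorphism $\Qb\simeq\Cc$. By the Grothendieck trace formula and
  proper base change, $T$ is an integral combination of the trace
  functions of Tate twists of the sheaves $R^if_{j!}\Qb$. These sheaves
  are constructible, and they are mixed by \cite[Th.~3.3.1]{deligne}.
  Choose a non-zero $\Delta\in\Ff_2[C]$ such that they are all lisse on
  $U=\{\Delta\neq0\}$. Their irreducible constituents on $U$ are pure, of
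  integral weights, by \cite[Th.~3.4.1]{deligne}. So on $U(k)$ we have
  \[
    T=\sum_in_it_i,
  \]
  where the $n_i$ are non-zero integers and the $t_i$ are the trace
  functions of pairwise non-isomorphic irreducible lisse sheaves
  $\mathcal F_i$, pure of weights $w_i$. If the sum is empty, we are done.
  Otherwise let $w_0=\max w_i$. Then $|T|\ll q^{w_0/2}$ on $U(k)$, and it
  suffices to show that $w_0\leq w$.

  Suppose that $w_i=w_j=w_0$. Then $q^{-w_0}t_i\overline{t_j}$ is the
  trace function of $\mathcal F_i\otimes\mathcal F_j^\vee$, which is pure
  of weight $0$. Let $V_{ij}$ be its space of coinvariants under the
  geometric fundamental group of $U$. The trace formula and
  \cite[Th.~3.3.1]{deligne} give
  \begin{equation}\label{eq-orth}
    q^{-M-w_0}\sum_{c\in U(k)}|T(k,c)|^2
    =\sum_{w_i=w_j=w_0}n_in_j\Tr(\mathrm{Fr}^h\mid V_{ij})+O(q^{-1/2}).
  \end{equation}
  The eigenvalues of Frobenius on $V_{ij}$ have modulus $1$. In
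  characteristic zero, a tensor product of irreducible finite-dimensional
  representations is semisimple. By Schur's lemma, the eigenvalue $1$
  therefore occurs once if $i=j$ and does not occur otherwise.

  The average of the right-hand side of \eqref{eq-orth} over $h\leq H$
  thus tends to $\sum_{w_i=w_0}n_i^2\geq1$ as $H\to\infty$. The left-hand
  side is $O(q^{w-w_0})$, so $w_0\leq w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}\,(4) and (5)]
  Expanding the entries of $W$, we get
  \[
    \Tr(W^\ell)=\sum_{S\subset\Zz/\ell\Zz}(-q)^{|S|-\ell}\,N_S(k,c).
  \]
  Here $N_S(k,c)$ counts the tuples $(x_i)_{i\in\Zz/\ell\Zz}$ of points of
  $k^a$ such that $x_i\neq x_{i+1}$ for all $i$ and $F(x_i,x_{i+1})=0$ for
  $i\in S$. Moreover, $\kappa_\ell nd^{\ell/2}$ is an integer multiple of
  an integral power of $q$. So Proposition~\ref{pr-weights} applies to
  $T_\ell$. Together with Proposition~\ref{pr-random} and
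  Lemma~\ref{lm-kronecker}, it gives $|T_\ell|\ll nd^{\ell/2}q^{-1/2}$ for
  $\Gamma(k)$. This is the moment estimate in~(5).

  If $\Gamma(k)$ has $E$ edges, then
  $\Tr(W^2)=2E(1-2/q)+n(n-1)/q^2$. The case $\ell=2$ therefore gives the
  average degree. Since $m$ is even, the case $\ell=m$ gives
  $\|W\|\ll n^{1/m}\sqrt d$. The matrix $A$ is obtained from $W-I/q$ by
  adding $J/q$, which is positive semidefinite of rank one. The
  eigenvalues of these two matrices interlace, and (4) follows.

  Finally, let $m$ grow so slowly that, for each large $h$, the first $m$
  moments of $W/\sqrt d$ are within $1/m$ of those of $\musc$. By the
  method of moments, the spectrum of $W/\sqrt d$ converges to $\musc$. By
  interlacing, so does that of $A/\sqrt d$.
\end{proof}

\section{Variants}\label{sec-variants}

The proof of Theorem~\ref{th-main}\,(1) makes little use of the fact that
the forbidden graph is complete. For a graph $H$ with $\nu$ vertices and
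$e$ edges, the classical probabilistic lower bound is
$r(H,K_t)\geq t^{(e-1)/(\nu-2)-o(1)}$ (see Spencer~\cite{spencer}). The
next result is a constructive counterpart, with a logarithmic loss in the
exponent.

\begin{theorem}\label{th-H}
  Let $H$ be a graph with $\nu$ vertices and more than $a\nu$ edges, where
  $a\geq2$ is an integer. Take $g=\nu-1$ and any even $m\geq\nu$. Then
  $\Gamma(k)$ is $H$-free for all large $h$, and these graphs show that
  \[
    r(H,K_t)\gg t^{a/\log_2(2\nu)}.
  \]
\end{theorem}

\begin{proof}
  Since $\binom\nu2>a\nu$, we have $g>2a$, so the parameters are
  admissible. Suppose that distinct points $x_1,\dots,x_\nu\in K^a$ form a
  copy of $H$. Number them so that $v_1,\dots,v_\rho$ is a basis of the
  span of the vectors $v_i=\Phi(x_i)$. Let $\delta_i$ be the number of
  neighbours of the $i$-th vertex of $H$ among the earlier vertices.

  For $i\leq\rho$, the vector $v_i$ satisfies $\delta_i$ orthogonality
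  relations and the equation $v_*=1$. These are independent, as in
  Section~\ref{sec-proof}. For $i>\rho$, it lies in the affine span of
  $v_1,\dots,v_\rho$, whose dimension is
  $\rho-1\leq\nu-1\leq2g+1-\delta_i$. In both cases, adjoining $v_i$
  raises the transcendence degree by at most $2g+1-\delta_i$. Hence
  \[
    \tau\leq\nu(2g+1)-|E(H)|<\nu(2g+1)-a\nu,
  \]
  which contradicts Lemma~\ref{lm-trdeg}. We conclude with
  Lemmas~\ref{lm-kronecker} and~\ref{lm-null} and
  Theorem~\ref{th-main}\,(2).
\end{proof}

The logarithm in these results comes entirely from Lemma~\ref{lm-rank}. A
random graph of density $1/q$ on $q^a$ vertices has independence number
$q^{1+o(1)}$, whereas the lemma gives about $q^{\log_2D}$. The lemma itself
cannot be improved.

\begin{proposition}
  If $D=2^j$, there is a matrix as in Lemma~\ref{lm-rank} with $t=D^h$.
\end{proposition}

\begin{proof}
  Index the rows and columns by the field with $q^j=D^h$ elements, and let
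  $G(x,y)$ be the norm of $x+y$ down to $k$. It vanishes only when $x=y$.
  Expanding
  \[
    G(x,y)=\prod_{i=0}^{j-1}\bigl(x^{q^i}+y^{q^i}\bigr)
  \]
  shows that $G$ has rank at most $2^j$.
\end{proof}

To reach the exponent $\Omega(s)$ with the graphs $\Gamma(k)$, one would
therefore have to use more about $F$ than its rank when bounding
independent sets. A bound $\alpha(\Gamma(k))\leq q^{O(1)}$, with an
absolute constant in the exponent, would suffice.

\begin{thebibliography}{99}

\bibitem{alon} N.~Alon, \emph{Explicit Ramsey graphs and orthonormal
    labelings}, Electron. J. Combin. \textbf{1} (1994), R12.

\bibitem{ap} N.~Alon and P.~Pudl\'ak, \emph{Constructive lower bounds for
    off-diagonal Ramsey numbers}, Israel J. Math. \textbf{122} (2001),
  243--251.

\bibitem{bbk} P.~Blagojevi\'c, B.~Bukh and R.~Karasev, \emph{Tur\'an
    numbers for $K_{s,t}$-free graphs: topological obstructions and
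    algebraic constructions}, Israel J. Math. \textbf{197} (2013),
  199--214.

\bibitem{bm} A.~Blokhuis and G.~E. Moorhouse, \emph{Some $p$-ranks related
    to orthogonal spaces}, J. Algebraic Combin. \textbf{4} (1995),
  295--316.

\bibitem{bradac} D.~Brada\v{c}, \emph{Off-diagonal Ramsey numbers},
  arXiv:2605.28793.

\bibitem{bukh} B.~Bukh, \emph{Random algebraic construction of extremal
    graphs}, Bull. Lond. Math. Soc. \textbf{47} (2015), 939--945.

\bibitem{ch} D.~Chawin and I.~Haviv, \emph{Nearly orthogonal sets over
    finite fields}, Proc. 40th Symposium on Computational Geometry, 2024.

\bibitem{deligne} P.~Deligne, \emph{La conjecture de Weil, II}, Publ.
  Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{dl} Z.~Dvir and S.~Lovett, \emph{Subspace evasive sets}, Proc.
  44th ACM Symposium on Theory of Computing, 2012, 351--358.

\bibitem{es} P.~Erd\H{o}s and G.~Szekeres, \emph{A combinatorial problem
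    in geometry}, Compositio Math. \textbf{2} (1935), 463--470.

\bibitem{ffkw} A.~Forey, J.~Fres\'an, E.~Kowalski and Y.~Wigderson,
  \emph{Spectrally indistinguishable pseudorandom graphs},
  arXiv:2511.21351.

\bibitem{jacobian} A.~Forey, J.~Fres\'an, E.~Kowalski and Y.~Wigderson,
  \emph{Jacobian graphs}, arXiv:2603.13198.

\bibitem{fk} \'E.~Fouvry and N.~Katz, \emph{A general stratification
    theorem for exponential sums, and applications}, J. Reine Angew. Math.
  \textbf{540} (2001), 115--166.

\bibitem{fw} P.~Frankl and R.~M. Wilson, \emph{Intersection theorems with
    geometric consequences}, Combinatorica \textbf{1} (1981), 357--368.

\bibitem{hmmw} I.~Haviv, S.~Mattheus, A.~Milojevi\'c and Y.~Wigderson,
  \emph{Larger nearly orthogonal sets over finite fields}, Discrete Math.
  \textbf{348} (2025).

\bibitem{im} F.~Ihringer and S.~Mattheus, \emph{An improved algebraic
    construction for Ramsey numbers}, arXiv:2608.21769.

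\bibitem{kzs} A.~Kandasamy, L.~Zhou and L.~Segal, \emph{An improved
    constructive lower bound for $r(5,t)$}, arXiv:2610.06969.

\bibitem{kpr} A.~Kostochka, P.~Pudl\'ak and V.~R\"odl, \emph{Some
    constructive bounds on Ramsey numbers}, J. Combin. Theory Ser. B
  \textbf{100} (2010), 439--445.

\bibitem{kst} T.~K\H{o}v\'ari, V.~T. S\'os and P.~Tur\'an, \emph{On a
    problem of K.~Zarankiewicz}, Colloq. Math. \textbf{3} (1954), 50--57.

\bibitem{li} X.~Li, \emph{Two source extractors for asymptotically optimal
    entropy, and (many) more}, Proc. 64th IEEE Symposium on Foundations of
  Computer Science, 2023.

\bibitem{ms} J.~A. Mingo and R.~Speicher, \emph{Sharp bounds for sums
    associated to graphs of matrices}, J. Funct. Anal. \textbf{262}
  (2012), 2272--2288.

\bibitem{mw} D.~Mubayi and J.~Williford, \emph{On the independence number
    of the Erd\H{o}s--R\'enyi and projective norm graphs and a related
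    hypergraph}, J. Graph Theory \textbf{56} (2007), 113--127.

\bibitem{shoup} V.~Shoup, \emph{New algorithms for finding irreducible
    polynomials over finite fields}, Math. Comp. \textbf{54} (1990),
  435--447.

\bibitem{spencer} J.~Spencer, \emph{Asymptotic lower bounds for Ramsey
    functions}, Discrete Math. \textbf{20} (1977), 69--76.

\bibitem{xu} J.~Xu, \emph{Stratification for multiplicative character
    sums}, Int. Math. Res. Not. (2020), no.~10, 2881--2917.

\end{thebibliography}

\end{document}
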